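\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\N}{\mathbb{Z}_{\ge0}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mel}{\mathsf{M}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oB}{\overline{B}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\wt}{wt}
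\numberwithin{equation}{section}

\begin{document}

\title{Mirror symmetry for disk invariants of invertible polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every invertible polynomial $W$ we define algebraic counts of $W$-spin disks. We prove that their generating functions are a universal unfolding of the transpose $W^T$ and its primitive form, written in flat coordinates. Chains, loops and broad insertions are allowed, in any number of variables. For $W=x^r$ the counts are the open $r$-spin invariants.
\end{abstract}

\maketitle

\section{Introduction}

Gross, Kelly and Tessler \cite{GKT1} showed that the open $r$-spin invariants of Buryak, Clader and Tessler \cite{BCT1,BCT2} build the mirror of the Landau-Ginzburg model $(\C,x^r,\mu_r)$. Their theorem says that
\begin{equation}\label{eq:GKT}
\sum_{k\ge0}\ \sum_{I=\{a_1,\dots,a_l\}}(-1)^{l-1}\frac{\left\langle\tau_0^{a_1}\cdots\tau_0^{a_l}\sigma^{k+1}\right\rangle^{\frac1r,o}}{k!\,|\Aut(I)|}\,t_I\,y^k,
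\qquad t_I=t_{a_1}\cdots t_{a_l},
\end{equation}
summed over multisets $I$ of integers between $0$ and $r-2$, is a universal unfolding of $y^r$ for which $dy$ is a primitive form and the $t_a$ are flat coordinates.

The natural range of such a statement is that of the Berglund-H\"ubsch construction \cite{BH}. Let $W=\sum_j\prod_ix_i^{E_{ji}}$ be an invertible polynomial in $n$ variables, let $G$ be its group of diagonal symmetries, and let $W^T=\sum_i\prod_jy_j^{E_{ji}}$. The mirror pair is
\[
(\C^n,W,G)\longleftrightarrow(\C^n,W^T,1).
\]
He, Li, Shen and Webb \cite{HLSW} proved that a certain standard monomial basis $\{y^a\}_{a\in D}$ of the Jacobian ring of $W^T$ determines a primitive form. They identified the resulting theory with the closed FJRW theory of $(W,G)$ when no variable of $W$ has weight $1/2$. On the open side, \eqref{eq:GKT} was extended to $x_1^{r_1}+x_2^{r_2}$ in \cite{GKT2}. Chains and loops bring two new difficulties: their spin bundles are not concave, and their state spaces contain broad sectors. The survey \cite[\S3]{GKT3} explains that, for want of a virtual class, open FJRW theory has been largely confined to concave theories with narrow insertions.

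We treat all invertible polynomials. By analogy with toric mirror symmetry \cite{CO,FOOO,Gr}, we count $W$-spin disks carrying sections whose boundary values lie on a torus. Fix twists $I=\{a_1,\dots,a_l\}$ in $\N^n$ and a boundary class $k\in\N^n$. Such disks are modelled by a complex Deligne-Mumford stack $X_{I,k}$ with a virtual class of dimension
\[
v(I,k)=\wt(k)+\sum_{\alpha=1}^l\bigl(1-\wt(a_\alpha)\bigr),
\]
where $\wt(k)$ is the weight of $y^k$ when $W^T$ has weight one. The number $2v(I,k)$ plays the role of the Maslov index. Rotation of the disk acts on $X_{I,k}$, with equivariant parameter $\hbar$. The \emph{disk invariants} $\nu_{I,k}\in\Q$ are the connected parts of the equivariant volumes:
\begin{equation}\label{eq:Z}
Z:=\sum_{I,k}\frac{t_I\,y^k}{|\Aut(I)|}\int_{[X_{I,k}]^{\vir}}1
=\exp\Bigl(\sum_{I,k}\frac{\nu_{I,k}}{|\Aut(I)|}\,t_I\,y^k\,\hbar^{-v(I,k)}\Bigr).
\end{equation}

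\begin{thm}\label{thm:A}
Let $W$ be any invertible polynomial. With $I$ running over multisets of elements of $D$, put
\[
W_\bt=\sum_{v(I,k)=1}\frac{\nu_{I,k}}{|\Aut(I)|}t_Iy^k,
\qquad
f_\bt=\exp\Bigl(\sum_{v(I,k)\le0}\frac{\nu_{I,k}}{|\Aut(I)|}t_Iy^k\hbar^{-v(I,k)}\Bigr),
\]
and let $\Omega=dy_1\wedge\dots\wedge dy_n$.
\begin{enumerate}[(a)]
\item The invariants with $v(I,k)\ge2$ vanish, and $W_\bt=W^T+\sum_{a\in D}t_ay^a+O(\bt^2)$ is a formal universal unfolding of $W^T$.
\item The form $f_\bt\,\Omega$ is primitive for $W_\bt$, and the $t_a$ are flat coordinates.
\item If $W^T$ is a simple singularity, then $f_\bt=1$, and each coefficient $\nu_{I,k}$ of $W_\bt$ is the degree of the virtual class of the proper stack $X_{I,k}/\C$. If $W=x^r$, then $W_\bt$ is the potential \eqref{eq:GKT}.
\item In general, the disks with $v\le0$ determine a canonical correction $\widetilde W_\bt\in\Q[y][[\bt]]$ of $W_\bt$, for which $\Omega$ itself is primitive and the $t_a$ are flat coordinates.
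\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} is a stronger form of (b), which allows arbitrary twists and computes the oscillatory integrals to all orders in $\hbar$. The correction in (d) cannot be omitted, see Example~\ref{ex:quartic}.

Our definition differs from those of \cite{BCT2,GKT2}, which use multisections over real orbifolds with corners. The agreement in rank one is an equality of numbers, deduced from \cite{GKT1}, and we do not compare the constructions geometrically. Our invariants involve one discrete choice, a fan $\Sigma$, which is unique if $W$ is Fermat or $n\le2$. The theorem holds for every choice.

Two other works are close to this one. Cho, Choa and Jeong \cite{CCJ} recover $W^T$ from Floer theory when $n=2$, and Maher \cite{Mah} predicts open FJRW invariants from the $B$-model. Several of our tools are borrowed. Open invariants were defined by localization in \cite{KL}, and equivariant volumes like \eqref{eq:Z} appear in \cite{Nek,Br}. Compactifying the fields of a Landau-Ginzburg model is the approach of \cite{CJR}, and non-concave closed invariants were computed by Gu\'er\'e \cite{Gu}. Our use of large roots follows \cite{ACW}. The proof of Proposition~\ref{prop:exp} adapts Givental's graph space argument \cite{Gi}. Proposition~\ref{prop:closed} is related to the shift operators of Iritani \cite{Ir}, who asked whether the mirror potential and the primitive form of a toric manifold both count disks.

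Section 2 expresses the oscillatory integrals of $W^T$ through a formal Mellin transform. Section 3 constructs the disk invariants. Section 4 contains the proof of Theorem~\ref{thm:A} and two examples.

\section{The $B$-model for invertible polynomials}

By \cite{KS}, an invertible polynomial is a sum, in disjoint sets of variables, of chains $x_1^{r_1}x_2+\dots+x_{s-1}^{r_{s-1}}x_s+x_s^{r_s}$ and loops $x_1^{r_1}x_2+\dots+x_s^{r_s}x_1$. As in \cite{HLSW}, all $r_j\ge2$. A Fermat monomial is a chain of length one. We write
\[
W=\sum_{j=1}^nW_j,\qquad W_j=x_j^{r_j}x_{j^+},
\]
where $j^+$ is the successor of $j$, and $x_{j^+}=1$ at the end of a chain. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$, let $\one=\sum e_i$, and let $b_i=Ee_i$. Then $W^T=\sum_iy^{b_i}$. For $c\in\Z^n$ put
\[
\wt(c)=\sum_i(E^{-1}c)_i,\qquad \theta(c)=E^{-1}(c+\one)=\gamma(c)+m(c),
\]
with $\gamma(c)\in[0,1)^n$ and $m(c)\in\Z^n$. The weights $\wt(e_j)$ are positive. We write $c\sim c'$ if $c-c'\in E\Z^n$, or equivalently if $\gamma(c)=\gamma(c')$. With the convention $\theta_{j^+}=0$ at the end of a chain,
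\begin{equation}\label{eq:theta}
r_j\theta_j(c)+\theta_{j^+}(c)=c_j+1.
\end{equation}

The set $D$ consists of the vectors $a$ with $0\le a_j\le r_j-1$ such that, in each chain, the longest final segment of $a$ of the form $(\dots,0,r_{s-2}-1,0,r_s-1)$ has even length. The monomials $y^a$, $a\in D$, form a basis of the Jacobian ring of $W^T$, and a good basis in the sense of Saito \cite[Definition 2.9 and Theorem 2.10]{HLSW}. In particular the forms $y^a\Omega$ are a basis of the polynomial $n$-forms modulo the image of $d+\hbar^{-1}dW^T\wedge$. Let $\Xi_a\in H_n(\C^n,\operatorname{Re}W^T/\hbar\ll0;\C)$ be the dual cycles:
\[
\int_{\Xi_a}y^{a'}e^{W^T/\hbar}\Omega=\delta_{aa'},\qquad a,a'\in D.
\]
Integrals depending on $\bt$ are understood as formal series in $\bt$. We denote by $\cI_l$ the ideal of series of order at least $l$ in $\bt$.

\begin{definition}[{\cite[\S3]{GKT1}, \cite[\S2.2.2]{HLSW}}]\label{def:flat}
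Let $F\in\C[y][[\bt]]$ be a universal unfolding of $W^T$ and let $f\in\C[y,\hbar][[\bt]]$. Then $f\Omega$ is a \emph{primitive form} with \emph{flat coordinates} $(t_a)_{a\in D}$ if
\[
\int_{\Xi_a}e^{F/\hbar}f\,\Omega=\delta_{a0}+t_a\hbar^{-1}+O(\hbar^{-2})\qquad\text{for all }a\in D.
\]
\end{definition}

For $a\in D$ let $U(a)=\{i\mid\theta_i(a)=1\}$ and $V(a)=\{i\mid\theta_i(a)=0\}$. These sets are nonempty exactly in the broad sectors.

\begin{lem}\label{lem:basis}
If $a\in D$, then $\theta(a)\in[0,1]^n$ and $|U(a)|=|V(a)|$. The monomials $W_i$ with $i\in U(a)$ involve pairwise disjoint sets of variables, all indexed by $U(a)\cup V(a)$. The same is true of the monomials $W_i$ with $i\in V(a)$.
\end{lem}

\begin{proof}
By \eqref{eq:theta}, $\theta_j$ is the image of $\theta_{j^+}$ under the contraction $u\mapsto(a_j+1-u)/r_j$, which maps $[0,1]$ into itself. In a chain we start from $u=0$, and in a loop we take the fixed point of the composite. So $\theta(a)\in[0,1]^n$. Moreover, $\theta_j=1$ if and only if $a_j=r_j-1$ and $\theta_{j^+}=0$, while $\theta_j=0$ if and only if $a_j=0$ and $\theta_{j^+}=1$. Hence $U(a)\cup V(a)$ is a union of loops of even length and final segments of chains of even length, along which $\theta$ alternates between $0$ and $1$. The claims follow.
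\end{proof}

Introduce variables $\lambda_1,\dots,\lambda_n$, and define a $\Q[\hbar^{\pm1}]$-linear map $\Mel$ on Laurent polynomials in $y$ by
\[
\Mel(y^c)=\prod_{i=1}^n\ \prod_{s=0}^{m_i(c)-1}\bigl(\lambda_i-(\gamma_i(c)+s)\hbar\bigr).
\]
For $m<0$ the product $\prod_{s=0}^{m-1}u_s$ means $\prod_{s=m}^{-1}u_s^{-1}$. The rational function $\Mel(y^c)$ is homogeneous in $(\lambda,\hbar)$ and regular at $\lambda=0$. Its Taylor series in $\lambda$ is therefore also its expansion at $\hbar=\infty$. We write $[\lambda^U]$ for the coefficient of $\prod_{i\in U}\lambda_i$.

\begin{prop}\label{prop:periods}
For $a\in D$ and $c\in\N^n$,
\[
\int_{\Xi_a}y^ce^{W^T/\hbar}\Omega=
\begin{cases}[\lambda^{U(a)}]\,\Mel(y^c)&\text{if }c\sim a,\\0&\text{otherwise.}\end{cases}
\]
\end{prop}

\begin{proof}
If $c\in D$, then $\Mel(y^c)=\prod_{i\in U(c)}\lambda_i$, and $c$ is determined by $\gamma(c)$ and $U(c)$. So the formula holds on the basis. It remains to show that the right-hand side vanishes on exact forms. These are spanned by $\Omega$ times the polynomials
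\[
R_{j,c}=\hbar(c_j+1)y^c+\sum_iE_{ji}y^{c+b_i},\qquad c+e_j\in\N^n,
\]
and we may assume that $c\sim a$. Since $\Mel(y^{c+b_i})=(\lambda_i-\theta_i(c)\hbar)\Mel(y^c)$, we have
\[
\Mel(R_{j,c})=\Bigl(\sum_iE_{ji}\lambda_i\Bigr)\Mel(y^c).
\]
It thus suffices to prove that $\Mel(y^c)$ vanishes to order at least $|U(a)|$ at $\lambda=0$.

One of the sets $U(a)$, $V(a)$ does not contain $j$. For each $i$ in that set we have $c_i\ge0$, so by \eqref{eq:theta} some variable $x_{i'}$ of $W_i$ has $\theta_{i'}(c)>0$. By Lemma~\ref{lem:basis}, this produces $|U(a)|$ distinct indices $i'$ for which $\theta_{i'}(c)$ is a positive integer. Each of the corresponding $\lambda_{i'}$ divides $\Mel(y^c)$.
\end{proof}

The same map interpolates Taylor coefficients, as in Ramanujan's master theorem.

\begin{lem}\label{lem:interp}
Let $Q\in\Q[y,\hbar^{\pm1}]$ have all its exponents in one class modulo $E\Z^n$. If $k$ lies in this class and all $m_i=m_i(k)$ are large, then the coefficient of $y^k$ in $Qe^{W^T/\hbar}$ is
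\[
\frac{\Mel(Q)|_{\lambda=\hbar\theta(k)}}{\prod_im_i!\,\hbar^{m_i}}.
\]
\end{lem}

\begin{proof}
Take $Q=y^c$ and put $m'=m(c)$. The coefficient is $\prod_i\hbar^{m_i'-m_i}/(m_i-m_i')!$, while $\Mel(y^c)$ specializes to $\prod_i\hbar^{m_i'}m_i!/(m_i-m_i')!$.
\end{proof}

\section{Disk invariants for invertible polynomials}

Without concavity, sections of the spin bundles can escape to infinity on sphere bubbles. We first enlarge $[\C^n/G]$ so that such families have limits.

Let $\sigma_0\subset\R^n$ be the cone spanned by $b_1,\dots,b_n$, and let $J=\{j\mid e_j\notin\sigma_0\}$. Give each $b_i$ height $0$, and give each $e_j$ with $j\in J$ a generic positive rational height $\eta_j$. The resulting regular subdivision is a simplicial fan $\Sigma$ with support $\R_{\ge0}^n$. It contains $\sigma_0$, and its rays are spanned by the $b_i$ and these $e_j$. After rescaling $\eta$, we may assume that changing one $\eta_j$ by $\pm1$ keeps it positive and does not change $\Sigma$.

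For positive integers $N=(N_j)_{j\in J}$, let $\cX_N$ be the toric Deligne-Mumford stack \cite{BCS} with fan $\Sigma$ and ray vectors $b_i$ and $N_je_j$. Its homogeneous coordinates $(x_i,p_j)$ range over an open set $\mathcal U\subset\C^n\times\C^J$ which depends only on $\Sigma$. Put $p_j=1$ for $j\notin J$. The functions
\[
w_j=p_j^{N_j}W_j(x)
\]
define a proper morphism $\cX_N\to\C^n$. It is projective on coarse spaces and is an isomorphism over the torus $T=(\C^*)^n$. The chart of $\sigma_0$ is $[\C^n/G]$, on which $\sum w_j=W$. For Fermat polynomials this chart is all of $\cX_N$.

Now fix $k\in\N^n$ and $I=\{a_1,\dots,a_l\}$, with arbitrary twists $a_\alpha\in\N^n$, and put $A=\sum a_\alpha$. A point of the Fulton-MacPherson space $\PP^1[l]$ of \cite{FM} is a genus zero stable map $\pi\colon(C,z_1,\dots,z_l)\to\PP^1$ of degree one. On $C$ we have the line bundles
\[
K_j=\omega_C\Bigl(-\sum_\alpha a_{\alpha j}z_\alpha\Bigr)\otimes\pi^*\OO\bigl((k_j+2)\infty\bigr),\qquad 1\le j\le n.
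\]

Let $\mathfrak M_I$ be the stack of points of $\PP^1[l]$ together with an unmarked genus zero twisted curve $\tC$ and a morphism $\tC\to C$ of degree one over each component of $C$. The \emph{main} component $C_0$ of $\tC$ is the one dominating $\PP^1$. Any other component is called \emph{vertical} if it is contracted in $C$, and a \emph{bubble} if not. The contraction, the points $z_\alpha$ and the map $\pi$ extend along every deformation of $\tC$. So $\mathfrak M_I$ is smooth over the stack of twisted curves. It has dimension $l$, and the locus where $\tC$ has $e$ nodes has codimension $e$.

\begin{definition}\label{def:X}
The stack $\oX_{I,k}$ parametrizes points of $\mathfrak M_I$ together with line bundles with sections $(L_i,x_i)_{1\le i\le n}$ and $(P_j,p_j)_{j\in J}$ on $\tC$, subject to the following conditions, in which $P_j=\OO$ for $j\notin J$.
\begin{enumerate}[(i)]
\item For each $j$, $\deg P_j=0$, and $W_j(L)\otimes P_j^{N_j}$ is isomorphic to the pullback of $K_j$. The isomorphism is not part of the data.
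\item The sections $(x,p)$ take values in $\mathcal U$, and none of them vanishes identically on $C_0$.
\item The isotropy groups act faithfully on $\bigoplus L_i\oplus\bigoplus P_j$. A vertical component on which all these bundles have degree zero contains at least three nodes.
\end{enumerate}
\end{definition}

By (i), the degrees of the $L_i$ are the entries of $d=E^{-1}(k-A)$. In particular $\oX_{I,k}$ is empty unless $k\sim A$.

Since $\pi_*\omega_C=\omega_{\PP^1}$, the space $H^0(C,K_j)$ embeds in the space of polynomial one-forms of degree at most $k_j$. So $p_j^{N_j}W_j(x)$ gives a nonzero form $w_j(z)\,dz$, well defined up to a scalar. The points $\pi(z_\alpha)$ and the zeros of the $w_j\in H^0(\OO(k_j))$ define a morphism
\[
\rho\colon\oX_{I,k}\longrightarrow\oB_{I,k}:=(\PP^1)^l\times\prod_j\operatorname{Sym}^{k_j}\PP^1 .
\]
We call the set of these points of $\PP^1$ the \emph{support}. Away from the support, $\tC\to\PP^1$ is an isomorphism and none of the sections vanishes. Let $X_{I,k}\subset\oX_{I,k}$ be the open substack where the support lies in $\C$.

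\begin{rmk}
Suppose the support lies in the open unit disk, and write $w_j=\prod_\zeta(z-\zeta)$. The functions $\prod_\zeta(1-\bar\zeta z)^{-1}$ form a holomorphic map from the closed disk to $T$, whose action turns each $w_j$ into a Blaschke product. The part of $\tC$ over the closed disk is then a spin disk with sections. In the frame $dz$, its boundary lies on the torus $\{|W_j(x)|=1\}\subset[\C^n/G]$, with winding numbers $k$. Dilation moves every point of $X_{I,k}$ into this open subset. This is the sense in which $X_{I,k}$ is a space of parametrized disks; compare \cite{CO}.
\end{rmk}

\begin{prop}\label{prop:proper}
The stack $\oX_{I,k}$ is a proper Deligne-Mumford stack with a $\mathrm{PGL}_2$-equivariant virtual class of dimension $v(I,k)$.
\end{prop}

\begin{proof}
The choices of isomorphisms in (i) form a $T$-torsor $\mathcal G\to\oX_{I,k}$. Let $\mathcal E\to C$ be the $\cX_N$-bundle associated with the $T$-bundle $(K_1,\dots,K_n)$. Let $\mathcal V$ be the scheme of points of $\PP^1[l]$ together with nonzero sections $w_j\in H^0(C,K_j)$. A point of $\mathcal G$ is a point of $\mathcal V$ together with a twisted stable map $\tC\to\mathcal E$ of prescribed degrees which lifts $w$. The morphism from $\mathcal E$ to the total space of $\bigoplus K_j$ is proper, and projective on coarse spaces. By \cite[Theorem 1.4.1]{AV}, $\mathcal G$ is Deligne-Mumford and proper over $\mathcal V$. The torus acts freely on $\mathcal V$, and $\mathcal V/T$ is closed in $\PP^1[l]\times\prod\PP^{k_j}$. Hence $\oX_{I,k}=[\mathcal G/T]$ is Deligne-Mumford and proper.

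Conditions (i)--(iii) are open, the first because $H^1(\tC,\OO)=0$. So $\oX_{I,k}$ is open in the stack of tuples of line bundles with sections over $\mathfrak M_I$. The usual relative obstruction theory of that stack has tangent complex $R\Gamma(\tC,\mathcal F)$, where
\begin{equation}\label{eq:obs}
\mathcal F=\bigoplus_i\bigl[\OO\xrightarrow{x_i}L_i\bigr]\oplus\bigoplus_{j\in J}\bigl[\OO\xrightarrow{p_j}P_j\bigr]
\end{equation}
sits in degrees $-1$ and $0$. By (ii) this tangent complex has amplitude $[0,1]$. Its rank is $\sum d_i$, and $l+\sum d_i=v(I,k)$. The whole construction is invariant under $\mathrm{PGL}_2$.
\end{proof}

Note that $\mathcal F$ is the cone of the infinitesimal torus action $\OO^n\to\mathcal T$, where $\mathcal T$ is the pullback of $T_{\mathcal E/C}$. The next lemma is the reason for introducing $N$.

\begin{lem}\label{lem:small}
There is a number $N(I)$, independent of $k$, such that if all $N_j>N(I)$, then at every point of $\oX_{I,k}$
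\[
\sum_S|\deg_SP_j|<1\qquad(j\in J),
\]
where $S$ runs over the components of $\tC$.
\end{lem}

\begin{proof}
Put $\delta_j(S)=N_j\deg_SP_j$. By (i), the vector $\kappa(S)=(\deg_SK_j)_j$ equals $\sum_i(\deg_SL_i)b_i+\sum_{j\in J}\delta_j(S)e_j$. Let $\eta'$ be obtained from $\eta$ by changing $\eta_j$ by $\pm1$. For a maximal cone $\sigma$, let $u_\sigma$ be the linear function which agrees with the new heights on the rays of $\sigma$. By convexity, it is at most the height on every other ray. The generic point of $S$ maps to the chart of some $\sigma$, and then the bundles attached to rays outside $\sigma$ have nonnegative degree on $S$. Therefore
\[
\eta'\cdot\delta(S)\ge u_\sigma(\kappa(S)).
\]
The right-hand side is zero if $S$ is vertical. If $S$ is a bubble, it is at least $-M$ for some $M\ge0$ independent of $k$ and $N$. For $S=C_0$ the left-hand side is nonnegative by (ii).

Using both signs, we get $|\delta_j(S)|\le\eta\cdot\delta(S)$ if $S$ is not a bubble, and $|\delta_j(S)|\le\eta\cdot\delta(S)+M$ if it is. There are at most $l$ bubbles, and $\sum_S\delta(S)=0$. Hence $\sum_S|\delta_j(S)|\le Ml$, and we take $N(I)=Ml$.
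\end{proof}

From now on all $N_j$ exceed $N(I')$ for every $I'\subseteq I$. Let $\C^*$ act on $\PP^1$ with tangent weight $\hbar$ at $0$, and put
\[
\beta_{I,k}=\rho_*[\oX_{I,k}]^{\vir}\in A_*^{\C^*}(\oB_{I,k})_\Q.
\]

\begin{lem}\label{lem:indep}
The class $\beta_{I,k}$ does not depend on $N$.
\end{lem}

\begin{proof}
We use the method of \cite{ACW}. It is enough to replace one $N_j$ by a multiple $qN_j$. Write $\oX$ and $\oX'$ for the old and new moduli stacks. Let $\mathfrak P$ be the stack over $\mathfrak M_I$ of pairs $(P,p)$ with $\deg P=0$, $\sum_S|\deg_SP|<1$ and $p|_{C_0}\ne0$. Its obstruction theory $R\Gamma([\OO\to P])$ has virtual dimension $l$. Over the locus of smooth curves, $\mathfrak P\to\mathfrak M_I$ is an isomorphism.

Suppose that $\tC$ has $e\ge1$ nodes. We claim that $h^0(P)\le e$. Fix a component $S$, and let $s_1,s_2,\ldots\in(-1,1)$ be the degrees of $P$ on the trees attached to $S$. The age of $P|_S$ at the $i$th node is the fractional part of $-s_i$, and $\deg_SP=-\sum s_i$. So the pushforward of $P|_S$ to the coarse curve has degree $\sum\lfloor-s_i\rfloor\le0$, and $h^0(P|_S)\le1$. If the numbers $s_i$ vanish for every $S$, then $P$ is trivial and $h^0(P)=1$. Otherwise one of the $e+1$ components has some $s_i>0$, and $P$ has no sections on it. This proves the claim.

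It follows that the nodal curves form a locus of dimension at most $(l-e)+(e-1)<l$ in $\mathfrak P$. Hence smooth curves are dense in $\mathfrak P$, and its virtual class is its fundamental class. By functoriality of virtual pullback \cite{Man}, $[\oX]^{\vir}$ is the virtual pullback of $[\mathfrak P]$ along the map given by $(P_j,p_j)$, with respect to the remaining summands of \eqref{eq:obs}.

Let $\mathfrak P'\to\mathfrak P$ parametrize genus zero twisted stable maps from a curve $\tC'$ to the stack of $q$th roots of $(P,p)$ over $\tC$, of degree one over each component. There are no markings, so no component of $\tC'$ is contracted. The morphism $\mathfrak P'\to\mathfrak P$ is proper by \cite{AV}, and it is an isomorphism over smooth curves. Remembering instead $\tC'$ and the root gives an \'etale morphism to $\mathfrak P$. So smooth curves are dense in $\mathfrak P'$, and $[\oX']^{\vir}$ is the virtual pullback of $[\mathfrak P']$.

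Passing to relative coarse spaces shows that $\oX'=\oX\times_{\mathfrak P}\mathfrak P'$. The relative obstruction theories agree, because pullback to $\tC'$ preserves cohomology. Virtual pullback commutes with proper pushforward \cite{Co,HW}, so $[\oX']^{\vir}$ pushes forward to $[\oX]^{\vir}$.
\end{proof}

\begin{lem}\label{lem:factor}
Let $I=I'\sqcup I''$ and $k=k'+k''$. Let $O\subset\oB_{I',k'}\times\oB_{I'',k''}$ be the open set where the two supports are disjoint. The pullback of $\beta_{I,k}$ under the \'etale addition map $O\to\oB_{I,k}$ is $(\beta_{I',k'}\times\beta_{I'',k''})|_O$.
\end{lem}

\begin{proof}
Outside its support, an object of $\oX_{I,k}$ is canonically isomorphic to $\PP^1$ with all pairs equal to $(\OO,1)$. An object over $O$ can thus be cut into two, each agreeing with it near one part of the support and trivial elsewhere. Conversely, two objects with disjoint supports can be pasted. Both operations work in families.

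Conditions (ii) and (iii) are local on $\PP^1$. So is the isomorphism in (i): it says that $W_j(L)\otimes P_j^{N_j}\otimes\omega_C^{-1}(\sum a_{\alpha j}z_\alpha)$ is pulled back from $\PP^1$, the integer $k_j$ being the number of zeros of $w_j$. We must check that $P_j$ has degree zero on each piece. This degree is an integer. It is also the sum of some of the $\deg_SP_j$ with $S\ne C_0$ and of a number between $0$ and $\deg_{C_0}P_j$. By Lemma~\ref{lem:small} it is zero. Thus
\[
\oX_{I,k}\times_{\oB_{I,k}}O\cong(\oX_{I',k'}\times\oX_{I'',k''})|_O.
\]
Pasting curves is \'etale from an open substack of $\mathfrak M_{I'}\times\mathfrak M_{I''}$ to $\mathfrak M_I$. The complex $\mathcal F$ is acyclic away from the support, so $R\Gamma(\mathcal F)$ is the direct sum of the complexes of the two pieces. The virtual classes therefore agree.
\end{proof}

\begin{definition}
Let $o\in\oB_{I,k}$ be the point with support contained in $\{0\}$. We set
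\[
Z_{I,k}(\hbar)=\int_{[X_{I,k}]^{\vir}}1:=\frac{\beta_{I,k}|_o}{e(T_o\oB_{I,k})}\in\Q\,\hbar^{-v(I,k)}.
\]
The series $Z\in\Q[\hbar^{\pm1}][[y,\bt]]$ and the invariants $\nu_{I,k}$ are defined by \eqref{eq:Z}, with one variable $t_c$ for each $c\in\N^n$.
\end{definition}

\section{Open Landau-Ginzburg mirror symmetry in dimension $n$}

We first show that $Z$ has the shape of an oscillatory integrand.

\begin{prop}\label{prop:exp}
We have $\nu_{I,k}=0$ whenever $v(I,k)\ge2$. The series $\hbar\log Z$ lies in $\Q[y,\hbar][[\bt]]$, and
\[
\hbar\log Z\equiv W^T+\sum_ct_cy^c\mod\cI_2.
\]
\end{prop}

\begin{proof}
Suppose that $l\le1$. Then $C=\PP^1$ and there are no bubbles, so the proof of Lemma~\ref{lem:small} gives $\deg_SP_j=0$ for all $S$. By (i) the $L_i$ also have degree zero on vertical components, and by (iii) there are no such components. Thus $\tC=\PP^1$ and the $p_j$ have no zeros. Therefore $X_{I,k}=\C^l\times\prod_i\operatorname{Sym}^{d_i}\C$ if $d\in\N^n$, and it is empty otherwise. It is unobstructed, with volume $\hbar^{-l}/\prod_id_i!\hbar^{d_i}$. Summing over $d$ gives
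\[
Z\equiv e^{W^T/\hbar}\Bigl(1+\hbar^{-1}\sum_ct_cy^c\Bigr)\mod\cI_2.
\]

In general, the fixed points of $\oB_{I,k}$ correspond to the ways of placing $(I',k')$ at $0$ and the complementary $(I'',k'')$ at $\infty$. By Lemma~\ref{lem:factor} and $\mathrm{PGL}_2$-invariance, such a point contributes $Z_{I',k'}(\hbar)Z_{I'',k''}(-\hbar)$ to the equivariant degree of $\beta_{I,k}$. The divisor $H=\sum_\alpha\{\pi(z_\alpha)=0\}$ restricts there to $|I'|\hbar$. Since $\oB_{I,k}$ is proper, the equivariant degrees of $\beta_{I,k}$ and $H\cap\beta_{I,k}$ are polynomials in $\hbar$. With $\partial=\sum_ct_c\,\partial/\partial t_c$, this says that
\[
Z(\hbar)Z(-\hbar)\qquad\text{and}\qquad\hbar\,(\partial Z)(\hbar)\,Z(-\hbar)
\]
lie in $\Q[\hbar][[y,\bt]]$. The first series has constant term $1$, so the quotient $\hbar\,\partial\log Z$ lies in this ring too. This proves the vanishing for $I\neq\emptyset$, and the case $I=\emptyset$ was computed above. Finally, for given $I$ only finitely many $k$ have $v(I,k)\le1$, because the weights are positive.
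\end{proof}

Consequently there are polynomials $Q_I\in\Q[y,\hbar^{\pm1}]$, with all exponents equivalent to $A$, such that
\[
\sum_kZ_{I,k}\,y^k=Q_I\,e^{W^T/\hbar}.
\]
We now compute $\Mel(Q_I)$ as an integral over closed curves.

Let $l\ge2$. For $(C',z_1,\dots,z_l,*)\in\overline{\mathcal M}_{0,l+1}$, consider the $\cX_N$-bundle over $C'$ associated with the line bundles $\omega_{C'}(*-\sum_\alpha a_{\alpha j}z_\alpha)$. The residue identifies its fibre over $*$ with $\cX_N$. Let $Y_I$ be the stack of such curves together with a one-pointed genus zero twisted stable map from a curve $\tC'$ to this bundle. We require that the map have degree one over each component of $C'$, that $\deg P_j=0$, and that the marked point, also written $*$, go to the origin $BG\subset[\C^n/G]$ in the fibre over $*$.

These line bundles have no sections, so the maps land in the locus $w=0$, and $Y_I$ is proper by \cite{AV}. It has the usual virtual class, with relative tangent complex $R\Gamma(\tC',\mathcal T(-*))$. The torus $T$ acts on $Y_I$, and we let $\lambda_i$ be its weight on the $x_i$-axis. Let $\psi$ be the equivariant cotangent class of the coarse curve of $\tC'$ at $*$.

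\begin{prop}\label{prop:closed}
For $l\ge2$,
\[
\Mel(Q_I)=|G|\sum_{s\ge0}\hbar^{-s-2}\int_{[Y_I]^{\vir}}\psi^s\ \in\ \hbar^{-2}\,\Q[\lambda][[\hbar^{-1}]].
\]
\end{prop}

\begin{proof}
Take $k\sim A$ with all $m_i=m_i(k)$ large. By Lemma~\ref{lem:small}, one $N$ serves for all $k$. We compute $Z_{I,k}$ by virtual localization \cite{GP,CKL}. On $X_{I,k}$ we fix the isomorphisms in (i) by making each $w_j$ monic.

The fixed locus lies over $o$. There $w_j=z^{k_j}$, and $\tC=C_0\cup\tC'$ with a single node joining the two parts over $z=0$. At this node $\omega_C$ is generated by $dz/z$, and $w_j\,dz=z^{k_j+1}dz/z$. Since $k+\one=E\theta(k)$ is interior to $\sigma_0$, the component $C_0$ maps to the chart $[\C^n/G]$ by
\[
x_i=z^{\theta_i(k)}.
\]
The node goes to the origin. Its monodromy $g=\exp(2\pi\sqrt{-1}\gamma(A))\in G$ does not depend on $k$. So $\tC'$ defines a point of $Y_I$.

Conversely, at every point of $Y_I$ we have $\deg L_i=-\theta_i(A)$. The monodromy at $*$ is therefore $g^{-1}$, and the curve can be glued to $C_0$. Gluing takes place over $B(G/\langle g\rangle)$, see \cite[\S5]{AGV}. The glued objects thus form an \'etale cover of $Y_I$ of degree $|G|/\operatorname{ord}(g)$.

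Rotation scales the form $z^{k_j}dz$ with weight $k_j+1$, and does not change the isomorphism class of the data on $\tC'$. We then restore the monic normalization by an element of $T$. So $\C^*$ acts on $Y_I$ through the cocharacter $k+\one$ of $T$, which amounts to the specialization $\lambda=\hbar\theta(k)$.

It remains to compare obstruction theories. In $\mathfrak M_I$, moving the node contributes a factor $\hbar$ to the Euler class of the normal bundle, and smoothing it contributes $(\hbar-\psi)/\operatorname{ord}(g)$. Since $R\Gamma(\tC',\OO(-*))=0$, there is a triangle
\[
R\Gamma(\tC',\mathcal T(-*))\longrightarrow R\Gamma(\tC,\mathcal F)\longrightarrow R\Gamma(C_0,\mathcal F)=\bigoplus_iH^0(C_0,L_i)/\C x_i .
\]
The $i$th summand on the right has basis $z^{\theta_i(k)-s}$ for $1\le s\le m_i$, with weights $s\hbar$. Altogether,
\[
Z_{I,k}=\frac{|G|}{\prod_im_i!\,\hbar^{m_i}}\left.\int_{[Y_I]^{\vir}}\frac1{\hbar(\hbar-\psi)}\right|_{\lambda=\hbar\theta(k)}.
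\]
Here the integral is the rational function of $(\lambda,\hbar)$ given by $T$-localization, and $\theta(k)$ is taken outside the finitely many hyperplanes on which one of its denominators vanishes.

The points $\theta(k)$ allowed so far are Zariski dense. By Lemma~\ref{lem:interp}, $\Mel(Q_I)$ equals $|G|$ times this rational function. Expand at $\hbar=\infty$. The coefficients are polynomials in $\lambda$ because $Y_I$ is proper.
\end{proof}

We can now state the mirror theorem for arbitrary twists. The variables $t_c$ with $c\notin D$ play the role of descendent variables.

\begin{thm}\label{thm:main}
For every invertible polynomial and every $a\in D$,
\[
\int_{\Xi_a}Z\,\Omega=\delta_{a0}+\hbar^{-1}\sum_{c\in\N^n}t_c\int_{\Xi_a}y^ce^{W^T/\hbar}\Omega
+\sum_{\substack{|I|\ge2\\A\sim a}}\frac{|G|\,t_I}{|\Aut(I)|}\sum_{s\ge0}\hbar^{-s-2}\,[\lambda^{U(a)}]\int_{[Y_I]^{\vir}}\psi^s .
\]
\end{thm}

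\begin{proof}
By Proposition~\ref{prop:exp}, $Q_\emptyset=1$ and $Q_{\{c\}}=y^c/\hbar$. For $|I|\ge2$, apply Propositions~\ref{prop:periods} and~\ref{prop:closed}.
\end{proof}

Next we define the correction $\widetilde W_\bt$. Let $\xi=\sum_j\wt(e_j)y_j\partial_{y_j}$ be the Euler field. Call a form \emph{radially exact} if it equals $d(he^{W^T/\hbar}\iota_\xi\Omega)$ for some $h\in\Q[y,\hbar^{\pm1}][[\bt]]$.

\begin{prop}\label{prop:absorb}
There is a unique $\widetilde W_\bt\in\Q[y][[\bt]]$ with $\widetilde W_{\mathbf 0}=W^T$ such that $e^{\widetilde W_\bt/\hbar}\Omega-Z\,\Omega$ is radially exact. It agrees with $\hbar\log Z$ modulo $\cI_2$.
\end{prop}

\begin{proof}
We have $\hbar\,d(he^{W^T/\hbar}\iota_\xi\Omega)=\mathsf K(h)e^{W^T/\hbar}\Omega$, where $\mathsf K(h)=W^Th+\hbar\operatorname{div}(h\xi)$. On monomials,
\[
\mathsf K(y^c)=\bigl(W^T+\hbar\wt(c+\one)\bigr)y^c,\qquad\wt(c+\one)>0.
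\]
Induction on the degree in $\hbar$ gives $\Q[y,\hbar]=\Q[y]+\mathsf K(\Q[y,\hbar])$. Also, if $h\ne0$, then $\mathsf K(h)$ involves at least two different powers of $\hbar$. Uniqueness follows by considering the lowest order in $\bt$ at which two solutions differ.

For existence, start with $F=\hbar\log Z$. Suppose that $F$ is independent of $\hbar$ modulo $\cI_l$, with $l\ge2$. Choose $h\in\Q[y,\hbar][[\bt]]$ of degree $l$ in $\bt$ so that $F+\mathsf K(h)$ is independent of $\hbar$ modulo $\cI_{l+1}$. Let $\phi$ be the time one flow of $h\xi$. Then $\phi^*(e^{F/\hbar}\Omega)=e^{F'/\hbar}\Omega$, where
\[
F'=F\circ\phi+\hbar\log\det(d\phi)\in\Q[y,\hbar][[\bt]],\qquad F'\equiv F+\mathsf K(h)\mod\cI_{l+1}.
\]
By Cartan's formula the two forms differ by a radially exact form. Replace $F$ by $F'$ and repeat. The limit is $\widetilde W_\bt$.
\end{proof}

The proof expresses each coefficient of $\widetilde W_\bt-W_\bt$ as a polynomial in the disk invariants, every term of which contains an invariant with $v\le0$.

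\begin{proof}[Proof of Theorem~\ref{thm:A}]
Set $t_c=0$ for $c\notin D$. Proposition~\ref{prop:exp} gives (a), and shows that $Z=e^{W_\bt/\hbar}f_\bt$ with $f_\bt\in\Q[y,\hbar][[\bt]]$. Theorem~\ref{thm:main} gives
\[
\int_{\Xi_a}e^{W_\bt/\hbar}f_\bt\,\Omega=\delta_{a0}+t_a\hbar^{-1}+O(\hbar^{-2}),
\]
which is (b). Radially exact forms integrate to zero, so Proposition~\ref{prop:absorb} gives (d).

If $W^T$ is simple, then $\wt(a)<1$ for all $a\in D$. Hence $v(I,k)$ is a positive integer whenever $k\sim A$ and $(I,k)\ne(\emptyset,0)$. So $f_\bt=1$. Suppose that $v(I,k)=1$. Since $v$ is additive, $Z_{I,k}=\nu_{I,k}/\hbar$. For the same reason, the cutting construction of Lemma~\ref{lem:factor} shows that every object of $X_{I,k}$ is supported at a single point. Translation gives $X_{I,k}\cong\C\times(X_{I,k}/\C)$, where the second factor is the locus on which the centre of mass of the points recorded by $\rho$ is $0$. This factor lies set-theoretically over $o$, so it is proper. Its virtual degree is $\hbar Z_{I,k}=\nu_{I,k}$.

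Finally let $W=x^r$. Both $W_\bt$ and \eqref{eq:GKT} have the form $y^r+\sum_{k\le r-2}u_k(\bt)y^k$. For such a polynomial, the coefficients of $\hbar^{-1}$ in the oscillatory integrals of $dy$ are formal functions of $u$ whose differential at $0$ is the identity. For both potentials $u(\bt)$ is the inverse of this map, by (b) and by \cite[Theorem 1.1]{GKT1} respectively. So the potentials coincide.
\end{proof}

\begin{ex}
Let $W=x_1^rx_2+x_2^2$, so that $W^T=y_1^r+y_1y_2^2$ is the $D_{r+1}$ singularity. The standard basis is $1,y_1,\dots,y_1^{r-1},y_2$. For $l\ge2$, the conditions $k\sim A$ and $v=1$ force the twists to be of the form $(a_\alpha,0)$, and $k=(k_1,0)$ with $k_1=\sum a_\alpha-(l-1)r$. By Proposition~\ref{prop:periods}, the periods of $y_1^c$ are those of $y^{2c}$ for the potential $y^{2r}$. The last step of the preceding proof and the closed formula of \cite[Theorem 1.2]{BCT2} then give
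\[
\nu_{I,k}=\frac{(2k_1+l-1)!}{(2k_1)!\,(2r)^{l-1}}.
\]
Non-concavity is visible for $I=\{(0,1),(0,1)\}$. Here $Q_I=y_2^2/\hbar^2$, and
\[
\Mel(Q_I)=\hbar^{-2}\,\frac{\lambda_2-\hbar/2}{\lambda_1+\hbar/(2r)}.
\]
So $|G|\deg[Y_I]^{\vir}=-r$, in accordance with the Jacobian relation $y_2^2=-ry_1^{r-1}$.
\end{ex}

\begin{ex}\label{ex:quartic}
Let $W=x_1^4+x_2^4$, and keep only the variable $t=t_{(2,2)}$. For $l=2$ we have $Y_I=BG$ and $\psi=0$, and the obstruction space has weights $\lambda_1,\lambda_2$. So $\Mel(Q_I)=\lambda_1\lambda_2/\hbar^2$, which means that $Q_I=\hbar^{-2}(y_1^4+\hbar/4)(y_2^4+\hbar/4)$. Modulo $t^3$,
\[
W_\bt=\Bigl(1+\frac{t^2}8\Bigr)W^T+ty_1^2y_2^2,\qquad
f_\bt=1+\frac{t^2}{32},\qquad
\widetilde W_\bt=\Bigl(1+\frac{t^2}{16}\Bigr)W^T+ty_1^2y_2^2 .
\]
In particular $\int_{\Xi_0}e^{W_\bt/\hbar}\Omega=1-t^2/32+O(t^3)$. Thus $\Omega$ is not primitive for $W_\bt$, and the disks of Maslov index zero are needed.
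\end{ex}

\end{document}
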